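\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcounter{exampleno}
\newenvironment{Example}{\refstepcounter{exampleno}\medbreak\noindent{\sc Example~\theexampleno.} }{\nobreak\hfill$\Box$\medbreak}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\blacksquare$\bigskip}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lie}{\operatorname{Lie}}

\title{\bf H\"older's theorem for generating trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a series with algebraic coefficients satisfies an algebraic differential equation, and its coefficients grow like $n!^s$ with $s>0$, then the accompanying exponential growth constant is a positive algebraic number. For generating trees whose multiplicities grow like powers of the label, we compute this constant: it is zero, or it is given by an abelian integral. It follows that, outside explicit degenerate cases, the generating function satisfies no algebraic differential equation at all. We obtain a complete criterion for ECO-systems with bounded jumps and polynomial multiplicities. We also classify all continued fractions with positive polynomial coefficients as algebraic, holonomic, differentially algebraic or hypertranscendental. As a by-product, $\sum z^{n^3}$ is hypertranscendental.
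\end{abstract}

\section{Introduction}

A generating tree builds a combinatorial class one unit of size at a time, the possible extensions of an object being determined by an integer label. It is specified by an axiom and a rule,
\begin{equation}\label{rule}
\Big[(k_*),\ \ (k)\leadsto \prod_j\,(k+j)^{c_j(k)}\Big],
\end{equation}
meaning that the root has label $k_*$ and that a node labeled $k$ has $c_j(k)$ children labeled $k+j$. We call $j$ a {\em jump\/} and $c_j(k)$ its {\em multiplicity}. When every node labeled $k$ has $k$ children, (\ref{rule}) is an {\em ECO-system}.

Banderier, Bousquet-M\'elou, Denise, Flajolet, Gardy and Gouyou-Beauchamps~\cite{six} asked how the nature of the generating function can be read off the rule. They gave conditions for rationality and algebraicity. They then exhibited five similar systems with bounded jumps, three holonomic and two not, and left open the search for a general criterion. They singled out the jumps $-1,0,1$, which correspond to continued fractions~\cite{Fl}.

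We study this question one level higher in the hierarchy
\[
\hbox{rational}\ \subset\ \hbox{algebraic}\ \subset\ \hbox{holonomic}\ \subset\ \hbox{differentially algebraic}.
\]
A series is {\em differentially algebraic\/} ({\em D-algebraic\/}) if it satisfies a nontrivial polynomial equation $P(z,f,f',\dots,f^{(r)})=0$. Otherwise it is {\em hypertranscendental}, and in particular not holonomic.

Nonholonomy is routinely proved by asymptotic methods~\cite{FGS}. Proofs of hypertranscendence, starting with H\"older's for the Gamma function, usually rest on a functional equation. This is so for Klazar's theorem on Bell numbers~\cite{Kl}, and for its Galois-theoretic extensions by Adamczewski, Dreyfus and Hardouin~\cite{ADH} and by Bostan, Di Vizio and Raschel~\cite{BDR}. A general generating tree comes with no such equation in the size variable. We show that the growth of the coefficients, known only up to subexponential factors, is enough.

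\begin{Example}\label{zoo} {\em Some test cases}\\
The following systems will serve as illustrations. Children with a negative label are deleted.
\[
\begin{array}{ll}
{[(1),\ (k)\leadsto (k)^{k-1}(k+1)]} & (a)\\
{[(2),\ (2)\leadsto(2)(3),\ \ (k)\leadsto (k-1)(k)^{k-2}(k+1)\ \hbox{ for }k\ge3]}\qquad & (b)\\
{[(1),\ (k)\leadsto (1)(2)^2\cdots(k)^k(k+1)]} & (c)\\
{[(1),\ (k)\leadsto (k-1)^{\lfloor k/2\rfloor}(k+1)^{\lceil k/2\rceil}]} & (d)\\
{[(0),\ (k)\leadsto (k-2)^{k}(k+1)^{k+1}]} & (e)\\
{[(0),\ (k)\leadsto (k-1)^{k^m}(k+1)]} & (f)
\end{array}
\]
Systems $(a)$ and $(b)$ are the two nonholonomic systems of~\cite{six}, related to Bell and Bessel numbers. System $(c)$ gives the powered Catalan numbers~\cite{BBGR}.
\end{Example}

Our results are as follows.
\begin{itemize}
\item[---] {\em D-algebraic series.} If a D-algebraic series with algebraic coefficients has factorial growth, roughly $n!^s\mu^n$, then $\mu$ is a positive algebraic number (Section~\ref{sec:DA}).
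\item[---] {\em Growth of generating trees.} When the multiplicities behave like powers of $k$, the exponent $s$ is read off a Newton polygon, and $\mu$ is either $0$ or given by an abelian integral (Section~\ref{sec:growth}).
\item[---] {\em Hypertranscendental systems.} The generating function is hypertranscendental unless an explicit function attached to the rule vanishes at the origin or has a zero of multiplicity larger than $s$ (Section~\ref{sec:hyper}).
\item[---] {\em D-algebraic systems.} We decide D-algebraicity for all ECO-systems with bounded jumps and polynomial multiplicities. We decide both D-algebraicity and holonomy for all continued fractions with positive polynomial coefficients. Apart from the algebraic ones, only those of Hermite and Laguerre type are D-algebraic (Section~\ref{sec:class}).
\end{itemize}
The degenerate rules that remain undecided are described at the end of the paper.

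\paragraph{Notations.} Labels are nonnegative integers. Multiplicities may be any nonnegative rational numbers, and the weight of a walk on the labels is the product of the multiplicities of its steps. Let $f_n$ be the total weight of the walks of length $n$ starting from $k_*$, that is, the number of nodes at level $n$. Let $e_n$ be the weight of those that end at $k_*$, called {\em excursions}. We set $F(z)=\sum f_nz^n$ and $E(z)=\sum e_nz^n$.

The {\em order\/} $s$ and the {\em type\/} $\mu$ of a series $\sum a_nz^n$ are
\[
s=\limsup_{n\to\infty}\frac{\log|a_n|}{n\log n},\qquad
\mu=\limsup_{n\to\infty}\Big(\frac{|a_n|}{n!^s}\Big)^{1/n}\in[0,\infty].
\]
We use freely the closure of D-algebraic functions under field operations, differentiation and composition.

\section{Growth of differentially algebraic series}\label{sec:DA}

Maillet~\cite{Mai} proved that a D-algebraic series has order $s<\infty$. Malgrange~\cite{Mal} and Cano~\cite{Ca} related the order to the Newton polygon of the linearized equation. For linear equations the type is classical too~\cite{Ra}. The following statement is natural in view of Braaksma's multisummability theorem~\cite{Br}, but we know of no reference for its assertion about the type. The proof is elementary. It combines P\'olya's peaks~\cite{Po} with the principle, familiar from Bender's work~\cite{Be}, that products of rapidly divergent series are asymptotically linear.

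\begin{Theorem}\label{thm:DA}
Let $f=\sum a_nz^n$ be a D-algebraic series with algebraic coefficients, of order $0<s<\infty$. Then $s$ is rational, and the type $\mu$ is finite, positive and algebraic.
\end{Theorem}

\Proof
Write $\vartheta=z\,d/dz$. Series over $\Qb$ that are linearly dependent over $\mathbb C$ are so over $\Qb$. Hence $P(z,f,\vartheta f,\dots,\vartheta^rf)=0$ for some nonzero $P\in\Qb[z,Y_0,\dots,Y_r]$. Choose $P$ of least total degree $p$ in the $Y_i$. Then the series $\ell_i=(\partial P/\partial Y_i)(z,f,\dots,\vartheta^rf)$ are not all zero. Define polynomials $q_j\in\Qb[X]$ by
\[
\sum_{i=0}^r\ell_i(z)X^i=\sum_{j\ge0}q_j(X)z^j .
\]
Let $\Delta$ be the maximum of $\deg q_j-sj$ over the nonzero $q_j$. Since $\deg q_j\le r$ and $s>0$, it is attained on a finite set $\Lambda$ of indices. Let $\kappa_j$ be the leading coefficient of $q_j$, and put
\[
\chi(X)=\sum_{j\in\Lambda}\kappa_jX^{-j}.
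\]
We prove that $\mu$ is the modulus of a nonzero root of $\chi$. This gives the theorem, because the existence of such a root forces $|\Lambda|\ge2$, so that $s$ is rational.

\medskip\noindent{\em Step 1: peaks.}
For $m\ge1$, let $u_m=|a_m|^{1/m}/m^s$, and let $U=\limsup u_m$. Then $\mu=e^sU$ and $\limsup\log u_m/\log m=0$. Fix $\eps\in(0,s)$ and write $\rho(m,n)=\max(m/n,n/m)$. We claim that there is a sequence of integers $n\to\infty$ along which
\begin{equation}\label{peak}
u_n\to U,\qquad u_n=n^{o(1)},\qquad u_m\le u_n\,\rho(m,n)^\eps\quad\hbox{for all }m\ge1 .
\end{equation}
First choose $N\to\infty$ with $u_N\to U$ and $u_N=N^{o(1)}$. If $U=0$, the second condition can be met and implies the first; if $U>0$, the first implies the second. Let $n$ be an index $m$ maximizing $u_m\,\rho(m,N)^{-\eps}$. It exists because $u_m=O(m^{\eps/2})$. The last property in (\ref{peak}) follows from $\rho(m,N)\le\rho(m,n)\rho(n,N)$. Moreover
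\[
u_n\ge u_N\,\rho(n,N)^\eps .
\]
This forces $n\to\infty$, and then $u_n\to U$. It also shows that $u_N\ge N^{-\eta}$ implies $u_n\ge n^{-\eta}$ when $0<\eta\le\eps$. Hence $u_n=n^{o(1)}$.

From now on $n$ runs through this sequence. Put $\alpha=|a_n|^{1/n}=u_nn^s$ and $b_i=a_{n+i}/\alpha^{n+i}$. By (\ref{peak}),
\begin{equation}\label{bound}
|a_m|\le\alpha^m(m/n)^{(s-\eps)m}\quad(1\le m\le n),\qquad
|a_m|\le\alpha^m(m/n)^{(s+\eps)m}\quad(m\ge n).
\end{equation}
Thus $|b_0|=1$, and for each fixed $i$,
\begin{equation}\label{bi}
|b_i|\le e^{(s+\eps)i}+o(1)\quad(i\ge0),\qquad |b_i|\le e^{(s-\eps)i}+o(1)\quad(i\le0).
\end{equation}

\medskip\noindent{\em Step 2: an approximate linear recurrence.}
Fix $i\in\mathbb Z$ and $M\ge1$, and extract the coefficient of $z^{n'}$ in the equation, where $n'=n+i$. This coefficient is a sum of $O(n^p)$ terms, each of the form $O(n^{rp})\,a_{m_1}\cdots a_{m_h}$ with $h\le p$ and $m_1+\dots+m_h\le n'$. For $n'>2M$, at most one index in a term exceeds $n'-M$. The terms having such an index add up exactly to
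\[
\sum_{0\le j<M}q_j(n'-j)\,a_{n'-j}.
\]
In the other terms, convexity of $\log m!$ gives $m_1!\cdots m_h!\le(n'-M)!\,M!$. Put $\sigma=s-\eps$ and $B=\alpha(e/n)^\sigma$, so that $B=n^{\eps+o(1)}\ge1$. By (\ref{bound}) and $m^m\le e^mm!$, we have $|a_m|=O(B^mm!^\sigma)$, uniformly for $0\le m\le n'$. Each of these other products is therefore
\[
O\big(B^{n'}(n'-M)!^\sigma\big)=O\big(\alpha^{n'}n^{\sigma/2-\sigma M}\big).
\]
Dividing by $\alpha^{n'}$, we obtain
\[
\sum_{0\le j<M}q_j(n'-j)\,\alpha^{-j}\,b_{i-j}=O\big(n^{(r+1)p+s-\sigma M}\big).
\]
Take $M>\max\Lambda$ so large that the exponent on the right is less than $\Delta$, and divide by $n^\Delta$. Since $\alpha^{-j}=n^{-sj}u_n^{-j}$ and $u_n=n^{o(1)}$, there is an $\eta>0$ such that
\begin{equation}\label{approx}
\sum_{j\in\Lambda}(\kappa_j+o(1))\,u_n^{-j}\,b_{i-j}=O(n^{-\eta}).
\end{equation}

\medskip\noindent{\em Step 3: passing to the limit.}
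If $U=0$, take $i=\max\Lambda$; if $U=\infty$, take $i=\min\Lambda$. In both cases, multiplying (\ref{approx}) by $u_n^i$ gives $b_0\to0$, which is false. Hence $0<U<\infty$.

Along a subsequence, every $b_i$ converges. The limit is a nonzero two-sided sequence satisfying $\sum_{j\in\Lambda}\kappa_jU^{-j}b_{i-j}=0$ for all $i$. It is thus a sum of terms $p_\xi(i)(\xi/U)^i$, where the $p_\xi$ are polynomials and $\xi$ runs over the nonzero roots of $\chi$. If $p_\xi\ne0$, the two bounds (\ref{bi}) give $e^{s-\eps}\le|\xi|/U\le e^{s+\eps}$. As $\chi$ does not depend on $\eps$, some root has modulus $e^sU=\mu$.
\qed

The theorem has immediate uses outside our main subject.

\begin{Example} {\em Ordinary versus exponential generating functions}\\
Suppose that a sequence of rational numbers has an exponential generating function whose radius of convergence is finite and transcendental. Then its ordinary generating function is hypertranscendental. This covers labeled trees ($\mu=e$) and alternating permutations ($\mu=2/\pi$). It also covers the Fishburn numbers, which count interval orders and ascent sequences, since $\mu=6/\pi^2$ by~\cite{Za}.
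\end{Example}

\begin{Example} {\em Cubes and plane partitions}\\
Let $g$ be a D-algebraic function, holomorphic in a sector at $0$, with an asymptotic power series there. This series satisfies the same equation as $g$, because the expansion can be differentiated in a smaller sector. For instance, $\Gamma'(x)/\Gamma(x)-\log x$ has an expansion in $1/x$ with rational coefficients, order $1$ and type $1/(2\pi)$. We thus recover H\"older's theorem from the transcendence of $\pi$.

Now let $m\ge3$ be odd. The Mellin transform~\cite{FGD} gives, for $|\arg t|\le\pi/4$,
\[
\sum_{n\ge1}e^{-n^mt}-\Gamma(1+1/m)\,t^{-1/m}\ \sim\ \sum_{j\ge0}\zeta(-mj)\frac{(-t)^j}{j!}.
\]
The coefficients are rational. For odd $j$ we have $|\zeta(-mj)|\sim2\,(mj)!/(2\pi)^{mj+1}$, and for even $j>0$ they vanish. The order is $m-1$ and the type is $(m/2\pi)^m$. Hence {\em $\sum_nz^{n^m}$ is hypertranscendental for every odd $m\ge3$}. The gap theorem of Lipshitz and Rubel~\cite{LR} does not reach these series, and we know of no earlier proof for $m=3$.

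Similarly, MacMahon's series $M(z)=\prod_{n\ge1}(1-z^n)^{-n}$ satisfies
\[
\log M(e^{-t})-\frac{\zeta(3)}{t^2}-\frac{\log t}{12}-\zeta'(-1)\ \sim\ \sum_{j\ge1}\zeta(-1-j)\,\zeta(1-j)\frac{(-t)^j}{j!}.
\]
The right-hand side has order $1$ and type $1/(4\pi^2)$, so $M$ is hypertranscendental.
\end{Example}

\section{Growth of generating trees}\label{sec:growth}

We call the system (\ref{rule}) {\em regular\/} if it satisfies the following conditions.
\begin{itemize}
\item[$(i)$] All jumps are at most some constant $D$, and infinitely many labels occur in the tree.
\item[$(ii)$] For each $j$, either $c_j(k)=0$ for large $k$, or $c_j(k)\sim\gamma_jk^{d_j}$ with $\gamma_j>0$ algebraic and $d_j$ rational. We denote by $J$ the set of jumps of the second kind.
\item[$(iii)$] Either backward jumps are bounded, or there are a negative $h\in J$ and a constant $C$ such that $c_j(k)\le C|j|^Ck^{d_h}$ for all $j<0$ and $k\ge1$.
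\end{itemize}
Conditions $(ii)$ and $(iii)$ hold for polynomial multiplicities, including long backward jumps whose multiplicity is a polynomial in $j$ and $k$. By $(i)$, the set $J$ contains a positive jump.

A regular system is {\em connected\/} if its backward jumps are bounded and the axiom can be reached from every large label. Then $J$ also contains a negative jump. Whenever we study $E(z)$, we assume that the system is connected.

Define
\[
\psi(\theta)=\max_{j\in J}\,(d_j-\theta j),\qquad s=\min_\theta\psi(\theta),
\]
where $\theta$ ranges over $(-\infty,0]$ when we study $F$, and over $\mathbb R$ when we study $E$. Geometrically, we look for the lowest intercept of a line of slope $\theta$ lying above the points $(j,d_j)$. Only finitely many jumps are needed to compute $\psi$, since under $(iii)$ those below $h$ can be ignored. There are two cases.
\begin{itemize}
\item[---] The minimum is attained on an interval. We then say that the system is {\em stagnant}, and we choose $\theta$ in the interior of that interval.
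\item[---] The minimum is attained at a single point $\theta$.
\end{itemize}
In both cases we put
\begin{equation}\label{AI}
J^*=\{j\in J:\ d_j=s+\theta j\},\qquad A(S)=\sum_{j\in J^*}\gamma_jS^j,\qquad
I=\int_{S_0}^\infty\frac{dS}{S\,A(S)^{1/s}},
\end{equation}
where $S_0=1$ if we study $F$ and $\theta=0$, and $S_0=0$ otherwise. We always assume $s>0$.

In the stagnant case $J^*=\{0\}$, $s=d_0$ and $I=\infty$. In the other case $s$ is rational and $J^*$ contains a positive jump; if $S_0=0$, it also contains a negative one. Hence $0<I<\infty$. The set $J^*$ can be infinite only if $S_0=1$, and then $A(S)$ converges for $S>1$ by $(iii)$.

\begin{Theorem}\label{thm:growth}
For a regular system with $s>0$, the series $F$ has order $s$ and type
\[
\mu=(s/I)^s ,
\]
which means $\mu=0$ in the stagnant case. For a connected system the same holds for $E$, with the corresponding values of $s$ and $I$.
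\end{Theorem}

The formula comes from a dominant path of height proportional to $n$. For Dyck paths, saddle point computations of this kind are familiar in physics (see, {\em e.g.},~\cite{AD}).

\medskip
\Proof
Let $a_n$ denote $f_n$ or $e_n$. Introduce the modified multiplicities
\[
\tilde c_j(k)=c_j(k)\,\big(k!/(k+j)!\big)^\theta .
\]
The weight of a walk ending at $k$ is its modified weight times $(k!/k_*!)^\theta$. For fixed $j$, the ratio $\tilde c_j(k)/k^s$ tends to $\gamma_j$ if $j\in J^*$, and to $0$ otherwise.

\medskip\noindent{\em Upper bound.}
Fix $\eps>0$ and $u_0>S_0$, and let $A_\eps(u)=A(u)+\eps u^D$. We first show that, for a large constant $K$,
\begin{equation}\label{super}
\sum_j\tilde c_j(k)\,u^j\le(k+K)^sA_\eps(u)\qquad(k\ge0,\ u\ge u_0).
\end{equation}
The sequence $(\tilde c_j(k)k^{-s}u_0^j)_j$ is dominated by a summable sequence independent of $k\ge1$. This is clear for bounded jumps. If $\theta=0$, it follows from $(iii)$, since $s\ge d_h$ and $u_0>1$. If $\theta<0$, choose an integer $L\geq1$ with $|\theta|L\ge d_h-s$, and use $k!/(k+j)!\ge(k/L)^L(|j|-L)!$ for $-k\le j\le-L$. Since $u^j\le u^Du_0^{j-D}$, dominated convergence gives (\ref{super}) for large $k$, even with $K=0$. The finitely many other labels are handled by taking $K$ large.

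Now define, for $n\ge0$ and $m>0$,
\[
t(u)=\int_{u_0}^u\frac{dS}{S\,A_\eps(S)^{1/s}},\qquad H_n(m)=\inf_{u>u_0}u^m\,t(u)^{-sn}.
\]
The function $t$ is bounded, because $D\ge1$. For $n\ge1$ the infimum is therefore attained at some $u>u_0$, where the vanishing of the derivative gives $m^sA_\eps(u)=(sn/t(u))^s$. Taking $m=k+K$ and this value of $u$, we deduce from (\ref{super}) that
\[
\sum_j\tilde c_j(k)\,H_{n-1}(m+j)\ \le\ m^sA_\eps(u)\,u^m\,t(u)^{-s(n-1)}=(sn)^sH_n(m).
\]
On the admissible endpoints $k$, the factor $(k!/k_*!)^\theta$ is at most a constant times $u_0^{k+K}=H_0(k+K)$. Indeed, either $k=k_*$, or $\theta<0$, or $\theta=0$ and $u_0>1$. By induction on the length,
\[
a_n=O\big((s^nn!)^sH_n(k_*+K)\big)=O\big((s^nn!)^s\,t(u)^{-sn}\big)
\]
for each fixed $u>u_0$. Letting $u\to\infty$, $\eps\to0$ and $u_0\to S_0$, monotone convergence gives $\limsup(a_n/n!^s)^{1/n}\le(s/I)^s$.

\medskip\noindent{\em Lower bound, stagnant case.}
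It remains to see that the order is at least $s$. Go to a fixed large label, climb to height about $N/\log N$ by repeating a positive jump of $J$, and make $N$ jumps equal to $0$. For an excursion, come back down with a negative jump of $J$ and return to the axiom. The length is $N(1+o(1))$. The climb and the descent have weight at least $e^{-O(N)}$, so the total weight is at least $N^{sN(1-o(1))}$.

\medskip\noindent{\em Lower bound, other case.}
If $J^*$ is infinite, we use only its jumps $j\ge-b$; the corresponding integrals tend to $I$ as $b\to\infty$. So we may assume that $J^*$ is finite. Fix a label $k_1\geq 1$ of the tree such that $\tilde c_j(k)\ge\gamma_jk^s/2$ for all $j\in J^*$ and $k\ge k_1$. For excursions, we also require that the axiom can be reached from every $k\ge k_1$. Put
\[
\kappa(u)=A(u)^{-1/s},\qquad\pi_j(u)=\frac{\gamma_ju^j}{A(u)},\qquad v(u)=\sum_{j\in J^*}j\,\pi_j(u)=\frac{uA'(u)}{A(u)} .
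\]
Take $U$ large, and let $U'=1/U$ if $S_0=0$ and $U'=1$ if $S_0=1$. Let $u$ decrease from $U$ to $U'$ during a time interval $[0,T]$, according to $d\tau=-\kappa(u)\,du/(su)$. Then $d\kappa/d\tau=v(u)$. As $U\to\infty$, we have $T\to I/s$ and
\begin{equation}\label{action}
\int_0^Tv(u)\log u\,d\tau=\kappa(U')\log U'-\kappa(U)\log U+\int_{U'}^U\kappa(u)\frac{du}{u}\ \longrightarrow\ I .
\end{equation}

We count walks that follow the curve $N\kappa$, in three phases, using modified weights. Below, $\delta$ stands for quantities that can be made arbitrarily small by taking $U$ large, then $\eta$ small, then $N$ large.

First, go to $k_1$ and repeat a positive jump of $J^*$ until the label exceeds $N\kappa(U)$. This takes $n_1\le\delta N$ steps. The weight is at least $e^{-O(n_1)}n_1!^s$, hence at least $N^{sn_1}e^{-\delta N}$.

Next, cut $[0,T]$ into intervals of equal length $\eta$. In each interval, with $u$ taken at its left end, make $\lfloor N\eta\,\pi_j(u)\rfloor$ jumps $j$ for each $j\in J^*$, in any order. Whatever the order, the labels are $N(\kappa(u)+O(\eta))$, so a jump $j$ has weight $\gamma_j(N\kappa(u))^s(1+O(\eta))$. By Stirling's formula and $\kappa^sA=1$, the $n'$ steps of this interval contribute in total
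\[
N^{sn'}\exp\big(-N\eta\,v(u)\log u+O(N\eta^2)\big).
\]
By (\ref{action}), this phase has $n_2=NT+O(1)$ steps and weight at least $N^{sn_2}e^{-N(I+\delta)}$.

Finally, if $S_0=1$ we stop. If $S_0=0$, we repeat a negative jump of $J^*$ for as long as the label stays at least $k_1$. For excursions we then return to the axiom in boundedly many steps. The estimate is the same as in the first phase.

In all cases the endpoint factor $(k!/k_*!)^\theta$ is bounded below. We have found a length $n$ with $|n/N-I/s|\le\delta$ and $a_n\ge N^{sn}e^{-N(I+\delta)}$. Therefore
\[
(a_n/n!^s)^{1/n}\ \ge\ (es/I)^se^{-s}-\delta=(s/I)^s-\delta ,
\]
which completes the proof.
\qed

\section{Hypertranscendental systems}\label{sec:hyper}

Theorems~\ref{thm:DA} and~\ref{thm:growth} reduce our question to the arithmetic nature of $I$. We use W\"ustholz's analytic subgroup theorem in the following form~\cite{Wu}, \cite[Ch.~6]{HW}.

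\begin{quote}\em
Let $G$ be a connected commutative algebraic group over $\Qb$, and let $w\in\Lie G(\mathbb C)$ satisfy $\exp w\in G(\Qb)$. Then the smallest subspace of $\Lie G$ defined over $\Qb$ and containing $w$ is the Lie algebra of a connected algebraic subgroup of $G$.
\end{quote}

The function $A$ in (\ref{AI}) is a Laurent polynomial unless $J^*$ is infinite. In that case it is still rational if the long jumps have multiplicities that are polynomial in $j$ and $k$.

\begin{Theorem}\label{thm:hyper}
Consider the series $F$ of a regular system, or the series $E$ of a connected system, and assume $s>0$. This series is hypertranscendental in each of the following cases:
\begin{enumerate}
\item the system is stagnant;
\item the system is not stagnant, and $I$ is transcendental.
\end{enumerate}
The number $I$ is transcendental whenever $A$ is a rational function that does not vanish at $0$ and has no zero of multiplicity larger than $s$.
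\end{Theorem}

\Proof
The series has rational coefficients and order $s$. Its type is $0$ in the first case and transcendental in the second. Both are excluded by Theorem~\ref{thm:DA}.

We now prove the last assertion, by a standard use of W\"ustholz's theorem. Let $y=A(S)^{1/s}$ be the branch that is positive on $(S_0,\infty)$, and let $X$ be the smooth projective curve with function field $\Qb(S,y)$. The segment $[S_0,\infty]$ lifts to a path on $X$ with algebraic endpoints. The number $I$ is the integral of $\omega=dS/(Sy)$ along this path.

All poles of $\omega$ are simple. Indeed, above a zero $\xi$ of $A$ we write
\[
\omega=\frac{S-\xi}{Sy}\cdot\frac{dS}{S-\xi},
\]
where the first factor is regular by assumption, and the second is a logarithmic differential. At all other points, including those above $0$ and $\infty$, the function $1/y$ is regular and $dS/S$ is logarithmic. Since the integral converges, no pole lies on the path.

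Let $G$ be the generalized Jacobian of $X$ relative to the poles of $\omega$. As they are simple, $G$ is an extension of an abelian variety by a torus. Moreover, $\omega$ is the pullback of an invariant differential on $G$, that is, of a linear form $\ell$ on $\Lie G$ defined over $\Qb$~\cite[Ch.~V]{Se}. Our path thus defines a vector $w\in\Lie G(\mathbb C)$ with $\exp w\in G(\Qb)$ and $\ell(w)=I$.

Suppose that $I$ is algebraic, and apply the analytic subgroup theorem to the vector $(I,w)$ and the group $\mathbb G_a\times G$. We obtain a connected subgroup $H$ whose Lie algebra contains $(I,w)$ and lies in the hyperplane $\{(t,w'):t=\ell(w')\}$. This hyperplane does not contain $\Lie\mathbb G_a\times0$, so $H$ embeds in $G$. But $I\ne0$, so $H$ also maps onto $\mathbb G_a$. This is impossible, since a connected subgroup of $G$ is again an extension of an abelian variety by a torus.
\qed

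For a given set of jumps, the exceptions are confined to low degrees.

\begin{Corollary}
If a connected system satisfies $s\ge|J|-1$, then $E$ is hypertranscendental.
\end{Corollary}

\Proof
Here $s\ge1$. If the system is not stagnant, then $A$ has a pole at $0$ and at most $|J|$ terms. By the Vandermonde determinant, its zeros have multiplicity at most $|J|-1$.
\qed

\begin{Example} {\em The test cases}\\
For the series $F$ of Systems $(a)$, $(b)$ and $(c)$, the function $\psi$ equals $1$ on $[-1,0]$. These systems are stagnant, and $F$ is hypertranscendental. For $(a)$ this is Klazar's theorem.

For $(d)$ we find $s=1$, $\theta=0$, $A=(S+S^{-1})/2$ and $I=\pi/2$. For $(e)$ we find $s=1$, $\theta=0$, $A=S+S^{-2}$ and $I=(\log2+\pi/\sqrt3)/3$. Both series $F$ are hypertranscendental.

For the excursions of $(f)$, we have $s=m/2$ and $A=S+S^{-1}$, and $I=\frac12\mathrm B(1/m,1/m)$ is a Beta integral. Thus $E$ is hypertranscendental for all $m\ge2$. For $m=1$ it counts perfect matchings and is holonomic, so the condition on multiplicities cannot be dropped.
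\end{Example}

\section{Differentially algebraic systems}\label{sec:class}

In the two families discussed in~\cite{six}, the systems that escape Theorem~\ref{thm:hyper} really are D-algebraic.

\subsection{ECO-systems}

\begin{Proposition}\label{prop:affine}
Consider a system with bounded jumps such that $c_j(k)=\alpha_jk+\beta_j$ for $k\ge k_0$. Let $A_1(u)=\sum_j\alpha_ju^j$. If $A_1\neq0$ and $1/(uA_1(u))$ has a rational primitive, then $F$ and $E$ are rational functions of holonomic series. In particular, they are D-algebraic.
\end{Proposition}

\Proof
Let $A_0(u)=\sum_j\beta_ju^j$, and let $\mathcal L=uA_1(u)\,d/du+A_0(u)$ act on Laurent polynomials. Let $\varphi_t(u)$ be the formal solution of $\partial_t\varphi=\varphi A_1(\varphi)$ with $\varphi_0=u$. The method of characteristics gives, for $i\in\mathbb Z$,
\[
\Phi_i(t,u):=e^{t\mathcal L}u^i=\varphi_t(u)^i\exp\int_0^tA_0(\varphi_\tau(u))\,d\tau .
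\]
If $R$ is the rational primitive, then $R(\varphi_t(u))=R(u)+t$, so $\varphi$ is algebraic. The integral above equals $\int_u^{\varphi_t(u)}A_0(v)\,dv/(vA_1(v))$. Hence both logarithmic derivatives of $\Phi_i$ are algebraic, and $\Phi_i$ is holonomic in $(t,u)$. Its coefficients in $u$ and its value at $u=1$ are then holonomic in $t$~\cite{Li}. Multiplying the $n$th coefficient by $n!$, we obtain the same conclusion for $(1-z\mathcal L)^{-1}g$, for every Laurent polynomial $g$.

Let $F_k(z)$ count the nodes labeled $k$, and let $F(z,u)=\sum_kF_k(z)u^k$. The rule sends $u^k$ to $\mathcal Lu^k+r_k(u)$, where $r_k$ is a Laurent polynomial that vanishes for $k\ge k_0$. Therefore
\[
F(z,u)=(1-z\mathcal L)^{-1}u^{k_*}+z\sum_{k<k_0}F_k(z)\,(1-z\mathcal L)^{-1}r_k(u).
\]
Extracting the coefficients of $u^k$ for $0\le k<k_0$ gives a linear system for these $F_k$. Its entries are holonomic and its matrix is the identity at $z=0$. We solve it, and then set $u=1$ or extract the coefficient of $u^{k_*}$.
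\qed

Take an ECO-system with bounded jumps whose multiplicities are polynomials in $k$ for large $k$. They are nonnegative integers with sum $k$. So exactly one of them has the form $k+\hbox{constant}$, and the others are constant. We call the corresponding jump the {\em heavy\/} jump.

\begin{Theorem}\label{thm:eco}
Assume that infinitely many labels occur in such an ECO-system. Then $F$ is D-algebraic if and only if the heavy jump is not $0$.
\end{Theorem}

\Proof
If the heavy jump is $0$, then $\psi=1$ near $\theta=0$. The system is stagnant with $s=1$, and Theorem~\ref{thm:hyper} applies. If the heavy jump is $j\ne0$, then $1/(uA_1(u))=u^{-1-j}$, and Proposition~\ref{prop:affine} applies.
\qed

This explains the five examples of~\cite{six}. The three holonomic ones have heavy jumps $1$, $-1$ and $1$, and the other two have heavy jump $0$.

\subsection{Continued fractions}

By~\cite{Fl}, the excursions of the system $[(0),\ (k)\leadsto(k-1)^{\lambda_k}(k)^{b_k}(k+1)]$ are counted by
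\[
E(z)=\cfrac{1}{1-b_0z-\cfrac{\lambda_1z^2}{1-b_1z-\cfrac{\lambda_2z^2}{1-b_2z-\cdots}}}\ .
\]
Any rule with jumps $-1,0,1$ and axiom $(0)$ leads to such a fraction, with $b_k=c_0(k)$ and $\lambda_k=c_1(k-1)c_{-1}(k)$. Put $x=1/z$, and define the usual denominators by $Q_0=1$, $Q_1=x-b_0$ and $Q_{k+1}=(x-b_k)Q_k-\lambda_kQ_{k-1}$.

\begin{Theorem}\label{thm:cf}
Let $b_k\ge0$ and $\lambda_k>0$ be rational numbers, given for $k\ge k_0\ge1$ by polynomials $b(k)$ and $\lambda(k)$. Then $E$ is D-algebraic if and only if
\begin{equation}\label{HL}
b(k)=2\gamma k+\beta,\qquad\lambda(k)=\gamma^2k^2+\delta k+\nu
\end{equation}
for some constants $\beta,\gamma,\delta,\nu$. Assume that {\em(\ref{HL})} holds.
\begin{enumerate}
\item If $\gamma=\delta=0$, then $E$ is algebraic.
\item Otherwise $E$ is transcendental and satisfies a Riccati equation. It is holonomic if and only if the rational function $Q_{k_0}/Q_{k_0-1}$ satisfies, for $k=k_0$, the equation
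\begin{equation}\label{ric}
\big(\gamma(x-\beta+\gamma)+\delta\big)\,\frac{dV}{dx}=V^2-(x-b(k)+\gamma)\,V+\lambda(k).
\end{equation}
When there are no exceptional values, that is, $k_0=1$ and $b_0=b(0)$, this condition reads $\lambda(0)=0$.
\end{enumerate}
\end{Theorem}

The fractions (\ref{HL}) are those of the associated Hermite ($\gamma=0$) and Laguerre ($\gamma\ne0$) polynomials. Their Riccati equations are classical~\cite{Mag}; we rederive them below.

\medskip
\Proof
The system is connected. Let $d=\deg b$ (possibly $-\infty$) and $m=\deg\lambda$, so that $s=\max(d,m/2)$.

Suppose first that (\ref{HL}) fails. Then $s>0$. If $d>m/2$, the system is stagnant. Otherwise $m\ge2$, $s=m/2\ge1$, and
\[
A=S+\gamma_0+\gamma_{-1}S^{-1}.
\]
Here $\gamma_{-1}$ is the leading coefficient of $\lambda$, while $\gamma_0$ is that of $b$ if $d=m/2$, and is $0$ otherwise. A zero of multiplicity larger than $s$ must be a double zero, so that $\gamma_0^2=4\gamma_{-1}$ and $s=d=1$. This is (\ref{HL}). Hence Theorem~\ref{thm:hyper} shows that $E$ is hypertranscendental.

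Suppose now that (\ref{HL}) holds. Let $V_k=O(1/x)$, for $k\ge1$, be the tails of the fraction, defined by
\[
V_k=\frac{\lambda_k}{x-b_k-V_{k+1}},\qquad E=\frac{x}{x-b_0-V_1}.
\]
Let $\pi(x)$ be the coefficient of $dV/dx$ in (\ref{ric}). For every $k$, we have
\begin{equation}\label{pi}
\pi(x)=\gamma(x-b(k))+\lambda(k+1)-\lambda(k).
\end{equation}
For $k\ge k_0$, put $R_k=\pi V_k'-V_k^2+(x-b_k+\gamma)V_k-\lambda_k$. Substituting $V_{k+1}=x-b_k-\lambda_k/V_k$ and using (\ref{pi}) and $b_{k+1}=b_k+2\gamma$, we find
\[
R_k=V_k^2\,R_{k+1}/\lambda_k .
\]
All the $R_k$ are $O(1)$ and all the $V_k^2$ are $O(x^{-2})$, so $R_k=0$. Thus $V=V_{k_0}$ satisfies (\ref{ric}) with $k=k_0$.

The series $E$ is a M\"obius transform of $V$ over $\Q(x)$. By the recurrence for the $Q_k$, the pole of this transform is $W=Q_{k_0}/Q_{k_0-1}$. Hence $E=p+qY$, with $Y=1/(V-W)$, $p,q\in\Q(x)$ and $q\ne0$.

If $\gamma=\delta=0$, then $\pi=0$ and (\ref{ric}) is a quadratic equation. Otherwise $s>0$, so $E$ diverges by Theorem~\ref{thm:growth} and is transcendental. In that case (\ref{ric}) becomes, with $k=k_0$,
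\[
\pi Y'=\Omega\,Y^2-(2W-x+b(k)-\gamma)\,Y-1,\qquad
\Omega=\pi W'-W^2+(x-b(k)+\gamma)W-\lambda(k).
\]
If $\Omega=0$, this equation is linear and $Y$ is holonomic. If $\Omega\ne0$, then $Y^{(n)}$ is a polynomial in $Y$ over $\Q(x)$ of degree exactly $n+1$. Since $Y$ is transcendental, its derivatives are linearly independent, and $Y$ is not holonomic.

Finally, without exceptional values we have $W=x-b(0)$, and (\ref{pi}) gives $\Omega=-\lambda(0)$.
\qed

\section*{A short catalog}

The table lists some systems and the nature of their series. The first two lines are holonomic examples from~\cite{six}, and the third follows from Theorem~\ref{thm:cf}.

\begin{center}\small
\begin{tabular}{|c|l|c|c|c|l|}
\hline
Axiom & Rule & Series & $s$ & $\mu$ & Nature\\
\hline
$(2)$ & $(k)(k+1)^{k-1}$ & $F$ & $1$ & $1$ & holonomic\\
$(1)$ & $(k-1)^{k-1}(k+1)$ & $F$ & $1/2$ & $1$ & holonomic\\
$(0)$ & $(k-1)^{k+1}(k+1)$ & $E$ & $1/2$ & $1$ & D-algebraic, not holonomic\\
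\hline
$(1)$ & $(a)$: Bell & $F$ & $1$ & $0$ & hypertranscendental\\
$(2)$ & $(b)$: Bessel & $F$, $E$ & $1$ & $0$ & hypertranscendental\\
$(1)$ & $(c)$: powered Catalan & $F$ & $1$ & $0$ & hypertranscendental\\
$(1)$ & $(d)$ & $F$ & $1$ & $2/\pi$ & hypertranscendental\\
$(0)$ & $(e)$ & $F$ & $1$ & $3/(\log2+\pi/\sqrt3)$ & hypertranscendental\\
$(0)$ & $(f)$, $m\ge2$ & $E$ & $m/2$ & $\big(m/\mathrm B(\frac1m,\frac1m)\big)^{m/2}$ & hypertranscendental\\
\hline
\end{tabular}
\end{center}

Two questions are not settled here. First, when $A$ vanishes at $0$ or has a zero of multiplicity larger than $s$, the number $I$ may be algebraic. Our method then gives no answer outside the families of Section~\ref{sec:class}. An example is the series $F$ of the rule $(k)\leadsto(k-1)(k)^k(k+1)^{k^3+1}$, for which $A=S$. Second, we have not determined which of the D-algebraic series $F$ of Theorem~\ref{thm:eco} are holonomic.

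\end{document}
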